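\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[text={6in,8.6in},centering]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CL}{\mathcal L}
\newcommand{\CW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Bochner--Riesz means of critical order]{On Bochner--Riesz means of critical order and endpoint spectral multipliers on Heisenberg and M\'etivier groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bochner--Riesz means, spectral multipliers, sub-Laplacian, twisted Laplacian, atomic decomposition}
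\subjclass[2020]{Primary 42B15, 43A80; Secondary 22E30, 42B25}

\begin{abstract}
Let $\CL$ be a sub-Laplacian on a Heisenberg group, or on any M\'etivier group, of topological dimension $d$ and with first layer of dimension $d_1$. We show that the Bochner--Riesz means of $\CL$ are bounded on $L^p$ at the critical order $d(1/p-1/2)-1/2$ when $1<p<2(d_1+1)/(d_1+3)$, and at no lower order. For the Euclidean Laplacian, boundedness at the critical order is false. The result follows from a multiplier theorem with exactly $d|1/p-1/2|$ derivatives, whose H\"older--Zygmund form holds for all $1<p<\infty$, $p\neq2$. We also show that the weak type $(1,1)$ estimate fails with exactly $d/2$ derivatives in $L^2$.
\end{abstract}

\maketitle

\section{Introduction and Main results}

The $L^p$ theory of spectral multipliers of the Laplacian $\Delta$ on $\R^d$ is governed by the numbers
\begin{equation}\label{eq:indices}
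\alpha(p)=d\Big|\frac1p-\frac12\Big|,\qquad \delta(p)=\alpha(p)-\frac12 .
\end{equation}
Let $1<p<2(d+1)/(d+3)$. Then $F(-\Delta)$ is bounded on $L^p$ if $F$ satisfies a H\"ormander condition of order larger than $\alpha(p)$. In particular, the Bochner--Riesz operator $(1+\Delta)_+^\delta$ is bounded for $\delta>\delta(p)$. Both statements fail at the endpoint. Herz \cite{Herz} observed that the Bochner--Riesz kernel of order $\delta(p)$ is not in $L^p$, and the failure passes to all elliptic Laplacians by transplantation \cite{KST}. What remains true is a weak type bound \cite{C1,Tao}, and a multiplier theorem for the Besov space $B^{\alpha(p)}_{2,p}$, in which the last index cannot be increased \cite{See,LRS,Kim}.

In this article we study the endpoint problem for sub-Laplacians, where the answer turns out to be different. Let $G=\R^{d_1}\times\R^{d_2}$, $d_1,d_2\geq1$, with the group law
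\[
(z,u)(w,v)=\big(z+w,\,u+v+\tfrac12[z,w]\big),
\]
where $[\cdot,\cdot]$ is bilinear and skew-symmetric. For $\mu\in\R^{d_2}$ define $J_\mu$ by $\mu\cdot[z,w]=\langle J_\mu z,w\rangle$. We assume throughout that $G$ is a \emph{M\'etivier group}, that is, $J_\mu$ is invertible for every $\mu\neq0$. Then $d_1=2n$ is even and $d_2<d_1$. The Heisenberg groups are the case $d_2=1$. Let $X_j$ be the left invariant vector field which equals $\partial_{z_j}$ at the origin, and put
\[
\CL=-\sum_{j=1}^{d_1}X_j^2,\qquad d=d_1+d_2,\qquad Q=d_1+2d_2 .
\]
From now on \eqref{eq:indices} refers to this topological dimension $d$.

Let us describe the smoothness condition. A \emph{dyadic number} is one of $1,2,4,\dots$. Fix an even $\eta_0\in C_c^\infty(-1,1)$ which equals $1$ on $[-\frac12,\frac12]$. For a function $F$ on $\R$ and dyadic $R\geq 2$ let
\[
\widehat{F_1}=\eta_0\widehat F,\qquad \widehat{F_R}(s)=\big(\eta_0(s/R)-\eta_0(2s/R)\big)\widehat F(s).
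\]
The Besov norm is $\|F\|_{B^\alpha_{q,\infty}}=\sup_{R\geq1}R^\alpha\|F_R\|_q$. Fix $\varphi\in C_c^\infty(\frac14,4)$ with $\sum_{j\in\Z}\varphi(4^{-j}\lambda)=1$ for $\lambda>0$. Our first result is the following.

\begin{mainthm}\label{thm:mult}
Let $1<p<\infty$ and $2\leq q\leq\infty$ satisfy
\[
\frac1q<\frac{d_1+1}{2}\Big|\frac1p-\frac12\Big|.
\]
Then for every bounded Borel function $F$,
\[
\|F(\CL)\|_{L^p(G)\to L^p(G)}\lesssim\sup_{t>0}\|\varphi\,F(t\,\cdot)\|_{B^{\alpha(p)}_{q,\infty}} .
\]
\end{mainthm}

The choice $q=\infty$ is allowed for every $p\neq2$, and the choice $q=2$ is allowed when $|1/p-1/2|>1/(d_1+1)$. The space $B^\alpha_{2,\infty}$ contains the Sobolev space $H^\alpha$, so in the latter range H\"ormander's condition suffices at the critical order. By the lower bound of Martini and M\"uller \cite{MM2}, the order $\alpha(p)$ cannot be lowered for any $p$ and $q$.

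Since the last Besov index is $\infty$, Theorem \ref{thm:mult} applies to the Bochner--Riesz multiplier of critical order.

\begin{mainthm}\label{thm:BR}
Let $1<p<\frac{2(d_1+1)}{d_1+3}$ or $\frac{2(d_1+1)}{d_1-1}<p<\infty$, and let $\delta\geq0$. The operators $(1-\CL/t)_+^\delta$, $t>0$, are uniformly bounded on $L^p(G)$ if and only if
\[
\delta\geq d\Big|\frac1p-\frac12\Big|-\frac12 .
\]
\end{mainthm}

For example, on the first Heisenberg group the means of order $3/p-2$ are bounded on $L^p$ for $1<p<6/5$. We do not claim that the range of $p$ in Theorem \ref{thm:BR} is the largest possible. Theorem \ref{thm:mult} with $q=\infty$ also gives the following.

\begin{corollary}\label{cor:osc}
Let $1<p<\infty$ and $a>0$. Then $(1+\CL)^{-a\alpha(p)}e^{i\CL^a}$ is bounded on $L^p(G)$, and $\|\CL^{i\tau}\|_{L^p\to L^p}\lesssim(1+|\tau|)^{\alpha(p)}$ for $\tau\in\R$.
\end{corollary}

At $p=1$ the critical H\"ormander condition is not enough, even for a weak type estimate.

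\begin{mainthm}\label{thm:weak}
There is no constant $C$ such that
\[
\|F(\CL)\|_{L^1(G)\to L^{1,\infty}(G)}\leq C\sup_{t>0}\|\varphi\,F(t\,\cdot)\|_{H^{d/2}}
\]
for all $F\in C_c^\infty(0,\infty)$.
\end{mainthm}

\begin{remark}
\begin{enumerate}[(i)]
\item Niedorf \cite{N1,N2} proved $L^p$ bounds on Heisenberg type and M\'etivier groups under a H\"ormander condition of order larger than $\alpha(p)$. His range of $p$ lies in $[1,2(d_2+1)/(d_2+3)]$. Since $d_2<d_1$, Theorem \ref{thm:mult} extends this range and also reaches the endpoint.
\item M\"uller, Niedorf, Seeger and Stovall \cite{MNSS} recently proved $p$-dependent multiplier and Bochner--Riesz theorems on the Heisenberg groups. Among their open problems they ask for endpoint versions, modelled on those for compact manifolds, and for improved $p$-dependent theorems on M\'etivier groups. Theorem \ref{thm:mult} provides both. Its hypothesis is weaker than the elliptic model would suggest.
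\end{enumerate}
\end{remark}

On any stratified group, a H\"ormander condition of order larger than $Q/2$ gives weak type $(1,1)$, by the work of Christ \cite{C3} and Mauceri--Meda \cite{MaMe}. Hebisch \cite{Heb} and M\"uller--Stein \cite{MSt} lowered the threshold to $d/2$ on Heisenberg and related groups. Theorem \ref{thm:weak} shows that their strict inequality is needed. On Heisenberg type groups, endpoint estimates are known for wave operators and multipliers subordinated to them \cite{MSe}, and for oscillating multipliers as in Corollary \ref{cor:osc} \cite{BCGW}. We know of no earlier strong type bound for Bochner--Riesz means of positive critical order on a stratified group.

We take one idea from the proof by Basak and Jotsaroop \cite{BJ} of endpoint Hardy space estimates for the wave operator of the twisted Laplacian. The multiplier is expressed through the Schr\"odinger group, whose kernel is explicit (this goes back to \cite{MSe}). Two other steps resemble theirs. The twist is recentred at a given cube, after which Euclidean real variable theory applies, and a borderline dyadic sum is split at the size of an atom.

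The additional observation is the following. The Fourier transform in $u$ turns $\CL$ into a family of twisted Laplacians $\CL^\mu$, and the piece $F_R(\CL)$ is of critical size only where $|\mu|\simeq R^{-1}$. So different pieces are large on different parts of the function, whereas on $\R^d$ a single bump is extremal for all of them. Lemma \ref{lem:central} uses this to sum over $R$ with no summability assumption on $F$.

The article is arranged as follows. Section \ref{sec:prelim} collects kernel formulae and some facts on local $L^2$ averages. Section \ref{sec:atoms} contains the two decompositions used for summation. Theorem \ref{thm:mult} is proved in Section \ref{sec:main}, and Theorems \ref{thm:BR} and \ref{thm:weak} in Section \ref{sec:sharp}. Two routine lemmas are proved in Section \ref{sec:app}.

\medskip\noindent\textbf{Notations:} We write $A\lesssim B$ if $A\leq CB$, and $A\simeq B$ if also $B\lesssim A$. Constants may depend on $G$, the exponents and the fixed cutoff functions. The letter $N$ denotes an arbitrarily large number. The letter $\eps$ denotes a positive number which may change between statements.

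\section{Preliminaries}\label{sec:prelim}

Lebesgue measure is a bi-invariant Haar measure on $G$. The maps $\delta_t(z,u)=(tz,t^2u)$ are automorphisms, and $\CL$ is homogeneous of degree two. The Carnot--Carath\'eodory distance $|x|$ from $x=(z,u)$ to the origin satisfies $|z|\leq|x|\simeq|z|+|u|^{1/2}$. We write $F(\CL)f=f*K_F$, where $f*K(x)=\int f(y)K(y^{-1}x)\,dy$.

We need three standard facts. The map $F\mapsto K_F$ is continuous from $\mathcal S(\R)$ to $\mathcal S(G)$ \cite{Hul}. The kernel of $\cos(t\sqrt\CL)$ is supported in $\{|x|\leq|t|\}$ \cite{Mel}. Finally, by \cite{C3},
\begin{equation}\label{eq:planch}
\|K_F\|_2^2=c\int_0^\infty|F(\lambda)|^2\lambda^{Q/2-1}\,d\lambda .
\end{equation}
They lead to the following lemma, which is proved in the Appendix.

\begin{lemma}\label{lem:speed}
Let $\psi\in C_c^\infty(0,\infty)$ and let $k_s$ be the kernel of $e^{is\CL}\psi(\CL)$. There is a constant $C$ such that for $s\in\R$ and $r\geq C(1+|s|)$,
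\[
\|k_s\|_{L^1(|x|\geq r)}+\|k_s\|_{L^2(|x|\geq r)}\lesssim_Nr^{-N}.
\]
\end{lemma}

\subsection{The twisted Laplacians}
Let $U=-i\nabla_u$ and $f^\mu(z)=\int f(z,u)e^{-i\mu\cdot u}\,du$. Then $(F(\CL)f)^\mu=F(\CL^\mu)f^\mu$, where $\CL^\mu$ is a twisted Laplacian on $\R^{2n}$. The operator $F(\CL^\mu)$ is a twisted convolution: its integral kernel is $K_F^\mu(z-w)$ times a unimodular factor which does not depend on $F$.

For $\mu\neq0$ let $\pm ib_1,\dots,\pm ib_n$ be the eigenvalues of $J_\mu$, with $b_j>0$. Let $z^{(1)},\dots,z^{(n)}$ be the components of $z$ in corresponding orthogonal invariant planes. The M\'etivier condition gives $b_j\simeq|\mu|$, and after rescaling $u$ we may assume $b_j\geq8|\mu|$. With $L_\nu$ the Laguerre polynomials, we have for bounded, compactly supported $F$ (see \cite{MM1})
\begin{equation}\label{eq:laguerre}
K_F^\mu(z)=\sum_{\nu_1,\dots,\nu_n\geq0}F\Big(\sum_j(2\nu_j+1)b_j\Big)\prod_{j=1}^n\frac{b_j}{2\pi}L_{\nu_j}\big(\tfrac12b_j|z^{(j)}|^2\big)e^{-b_j|z^{(j)}|^2/4}.
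\end{equation}
The kernel of $e^{-\zeta\CL^\mu}$ is given by Mehler's formula (see \cite{MM2}),
\begin{equation}\label{eq:mehler}
\prod_{j=1}^n\frac{b_j}{4\pi\sinh(\zeta b_j)}\exp\Big(-\frac14b_j\coth(\zeta b_j)|z^{(j)}|^2\Big).
\end{equation}
This holds for $\operatorname{Re}\zeta>0$, and by continuity for $\zeta=-is$ when $0<|s|b_j<\pi$ for all $j$.

Fix $\chi\in C_c^\infty(\frac18,8)$ with $\chi=1$ on $[\frac14,4]$. Fix also $\widetilde\chi\in C_c^\infty(0,\infty)$ with $0\leq\widetilde\chi\leq1$ and $\widetilde\chi\chi=\chi$. We write $\chi_j=\chi(4^{-j}\CL)$. Let $\beta_0\in C_c^\infty(\R^{d_2})$ equal $1$ for $|\mu|\leq1$ and $0$ for $|\mu|\geq2$. Put $\beta=\beta_0-\beta_0(2\,\cdot)$ and choose $\widetilde\beta\in C_c^\infty(\R^{d_2}\setminus\{0\})$ with $\widetilde\beta\beta=\beta$. Since $\CL^\mu\geq8|\mu|$, for every dyadic $D_0$ we have
\begin{equation}\label{eq:partition}
\chi(\CL)=\chi(\CL)\Big(\sum_{1\leq D<D_0}\beta(DU)+\beta_0(D_0U)\Big).
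\end{equation}
Here and below $D$ is dyadic. For $1\leq p\leq2$ we also have
\begin{equation}\label{eq:orth}
\Big\|\sum_D\widetilde\beta(DU)g_D\Big\|_p^p\lesssim\sum_D\|g_D\|_p^p,\qquad
\Big\|\sum_j\chi_jg_j\Big\|_p^p\lesssim\sum_j\|g_j\|_p^p .
\end{equation}
These follow by interpolating the triangle inequality for $p=1$ with orthogonality for $p=2$.

\subsection{Local averages}
A \emph{box} is a set
\[
E=E(r,H)=\{(z,u):|z|\leq r,\ |u|\leq H\},\qquad H\geq r^2 .
\]
We write $cE=\delta_c(E)$. Boxes satisfy $E^{-1}=E$ and $E\cdot E\subset c_0E$, where $c_0\geq1$ depends only on $G$. Define
\[
A_Ef(x)=\Big(\frac1{|E|}\int_{xE}|f|^2\Big)^{1/2},\qquad A_r=A_{E(r,r^2)} .
\]
The next lemma is also proved in the Appendix.

\begin{lemma}\label{lem:boxes}
Let $1\leq p\leq2$. The following hold uniformly over all boxes.
\begin{enumerate}[(i)]
\item $\|f\|_p\leq\|A_Ef\|_p$, with equality for $p=2$.
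\item There is a partition $\{E_i\}$ of $G$, depending only on $E$, such that
\[
\|A_Ef\|_p^p\simeq|E|^{1-p/2}\sum_i\|f\|_{L^2(E_i)}^p .
\]
\item If $E\subset E'$, then $\|A_Ef\|_p\lesssim\|A_{E'}f\|_p$.
\end{enumerate}
\end{lemma}

\section{Central frequencies and atomic decomposition}\label{sec:atoms}

In this section $1<p<2$ and $\gamma=1/p-1/2$.

\subsection{Summation over the central frequencies}
The inequality $\sum_D\|\beta(DU)f\|_p^p\lesssim\|f\|_p^p$ is false for $p<2$. The following substitute is a localised relative of Jawerth's embedding \cite{Jaw}.

\begin{lemma}\label{lem:central}
Let $\omega\in C_c^\infty(\R^{d_2})$ and $r>0$. Let $D$ run over a set of dyadic numbers, and for each $D$ let $H_D\geq\max(D,r^2)$ be dyadic. Assume that the ratios $H_D/D$ are pairwise distinct. Then
\[
\sum_D\Big((D/H_D)^{d_2\gamma}\,\big\|A_{E(r,H_D)}\,\omega(DU)f\big\|_p\Big)^p\lesssim\|A_rf\|_p^p ,
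\]
with a constant depending only on $p$, $d_2$ and $\omega$.
\end{lemma}

\begin{proof}
Fix $z\in\R^{d_1}$. We centre the twist at $z$ by defining
\[
h(u)=\Big(\frac1{|\{|w|\leq r\}|}\int_{|w|\leq r}\big|f\big((z,u)(w,0)\big)\big|^2\,dw\Big)^{1/2}.
\]
Let $h_D$ be defined in the same way from $\omega(DU)f$. Since $(z,u)(w,v)=(z,u+v)(w,0)$, the number $A_{E(r,H)}f(z,u)^2$ is the mean of $h^2$ over the Euclidean ball with centre $u$ and radius $H$. In particular $\|h\|_p\leq\|A_rf(z,\cdot)\|_p$. Note that $p\gamma=1-p/2$. It therefore suffices to prove
\begin{equation}\label{eq:central}
\sum_DD^{d_2p\gamma}\sum_{I}\Big(\int_Ih_D^2\Big)^{p/2}\lesssim\|h\|_p^p ,
\end{equation}
where $I$ runs over the dyadic cubes of side $H_D$ in $\R^{d_2}$, and then to integrate in $z$.

Let $M$ be the Hardy--Littlewood maximal operator on $\R^{d_2}$ and let $\Omega_l=\{Mh>2^l\}$ for $l\in\Z$. Let $\Omega_{l,D}$ be the union of the dyadic cubes of side $D$ contained in $\Omega_l$. The operator $\omega(DU)$ is convolution in $u$ with a Schwartz function at scale $D$. Minkowski's inequality thus gives $\sup_Jh_D\lesssim\inf_JMh$ for every cube $J$ of side $D$. Hence
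\[
h_D^2\lesssim\sum_l4^l\one_{\Omega_{l,D}} .
\]
As $p/2\leq1$, the left side of \eqref{eq:central} is at most a constant times
\begin{multline*}
\sum_l2^{lp}\sum_DD^{d_2p\gamma}\sum_I|I\cap\Omega_{l,D}|^{p/2}\\
=\sum_l2^{lp}\int_{\Omega_l}\ \sum_{D:\,u\in\Omega_{l,D}}\Big(\frac{D^{d_2}}{|I_D(u)\cap\Omega_{l,D}|}\Big)^{p\gamma}du .
\end{multline*}
Here $I_D(u)$ is the dyadic cube of side $H_D$ containing $u$.

Let $P$ be the largest dyadic cube with $u\in P\subset\Omega_l$, and let $\ell$ be its side. If $u\in\Omega_{l,D}$, then $D\leq\ell$ and $P\subset\Omega_{l,D}$. So $|I_D(u)\cap\Omega_{l,D}|\geq\min(\ell,H_D)^{d_2}$, and the integrand is at most
\[
\sum_{D\leq\ell}(D/\ell)^{d_2p\gamma}+\sum_D(D/H_D)^{d_2p\gamma}\lesssim1 .
\]
We are left with $\sum_l2^{lp}|\Omega_l|\lesssim\|Mh\|_p^p\lesssim\|h\|_p^p$, which proves \eqref{eq:central}.
\end{proof}

\subsection{Atomic decomposition of \texorpdfstring{$L^p(G)$}{Lp(G)}}
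By \cite{C2} there are nested partitions $\mathcal D_j$, $j\in\Z$, of $G$ up to null sets, such that each $P\in\mathcal D_j$ has diameter $O(2^{-j})$ and contains a ball of radius $\simeq2^{-j}$. We call these sets cubes, and regard each cube $P$ as labelled by its generation $j(P)$. The following decomposition is of Chang--Fefferman type \cite{CF}. Heo, Nazarov and Seeger \cite{HNS} used it for radial Fourier multipliers, and we follow their argument when we combine the spectral scales.

\begin{lemma}\label{lem:atoms}
Let $f\in L^p\cap L^2(G)$. For each $l\in\Z$ there exist a number $V_l\geq0$, a family $\CW_l$ of disjoint cubes, and functions $a^l_{j,W}$ supported in $W$, for $W\in\CW_l$ and $j\geq j(W)$, with the following properties.
\begin{enumerate}[(i)]
\item For fixed $j$ the functions $a^l_{j,W}$ live on disjoint sets, and their sum is $\chi_jf$.
\item $\sum_l2^{lp}V_l\lesssim\|f\|_p^p$.
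\item Put $c^l_W=\big(\sum_j\|a^l_{j,W}\|_2^2\big)^{1/2}$. Then for $1\leq t\leq2$,
\[
\sum_{W\in\CW_l}|W|^{1-t/2}(c^l_W)^t\lesssim2^{lt}V_l .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Define
\[
Sf=\Big(\sum_j\sum_{P\in\mathcal D_j}|P|^{-1}\|\chi_jf\|_{L^2(P)}^2\one_P\Big)^{1/2}.
\]
Since $K_\chi$ is a Schwartz function, $\sup_P|\chi_jf|\lesssim\inf_PM_G(\widetilde\chi(4^{-j}\CL)f)$ for $P\in\mathcal D_j$. Here $M_G$ is the Hardy--Littlewood maximal operator on $G$. The Fefferman--Stein and Littlewood--Paley inequalities on $G$ (see \cite{FS,GLY}) give $\|Sf\|_p\lesssim\|f\|_p$. So (ii) holds with $V_l=|\Omega_l|$, where now $\Omega_l=\{Sf>2^l\}$.

Let $\CW_l$ consist of the maximal cubes $W$ with $|W\cap\Omega_l|>|W|/2$. They are disjoint, and $\sum_{W\in\CW_l}|W|\leq2V_l$. If $P\in\mathcal D_j$ and $\one_P\chi_jf\neq0$, there is a largest $l=l(P)$ with $|P\cap\Omega_l|>|P|/2$. Let $a^l_{j,W}$ be the sum of $\one_P\chi_jf$ over the $P\in\mathcal D_j$ with $l(P)=l$ and $P\subset W$. Then (i) holds.

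If $l(P)=l$, then $|P\setminus\Omega_{l+1}|\geq|P|/2$. Hence
\[
\sum_{W\in\CW_l}(c^l_W)^2\leq2\sum_{W\in\CW_l}\int_{W\setminus\Omega_{l+1}}(Sf)^2\lesssim4^lV_l ,
\]
and (iii) follows from H\"older's inequality.
\end{proof}

\section{Sharp bounds for spectral multipliers on \texorpdfstring{$L^p(G)$}{Lp(G)}}\label{sec:main}

In this section we prove Theorem \ref{thm:mult}. By duality we may take $1<p<2$, and we keep the notation $\gamma=1/p-1/2$. For functions supported in a fixed interval, the $B^\alpha_{q,\infty}$ norm controls the same norm with a smaller $q$. So we may assume
\begin{equation}\label{eq:exponents}
\gamma\leq\frac1q\leq\frac12,\qquad\frac1q<\frac{d_1+1}2\,\gamma .
\end{equation}

The basic pieces are the operators
\begin{equation}\label{eq:T}
T=(m\chi)(\CL)\,\omega(\Lambda U),\qquad\supp\widehat m\subset[-2R,2R].
\end{equation}
Here $\Lambda\leq R$ are dyadic and $\omega\in C_c^\infty(\R^{d_2})$ is fixed. When $\Lambda<R$ we require that $\omega$ vanish near the origin. We need two estimates for these pieces.

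\begin{lemma}\label{lem:restriction}
Let $1\leq p_0<2(d_1+1)/(d_1+3)$ and $0<|\mu|\lesssim\Lambda^{-1}$. For $m$ as in \eqref{eq:T},
\[
\|(m\chi)(\CL^\mu)\|_{L^{p_0}(\R^{d_1})\to L^2(\R^{d_1})}\lesssim(R/\Lambda)^{1/2}\|m\|_2 .
\]
\end{lemma}

\begin{lemma}\label{lem:local}
Let $K$ be the kernel of the operator \eqref{eq:T} and let $0<\sigma<1$. If $C$ is large enough and $B=C(R/\Lambda)^\sigma E(\Lambda,\Lambda R)$, then
\[
\|K\|_{L^1(G\setminus B)}\lesssim_{\sigma,N}R^{-N}\|m\|_2 .
\]
\end{lemma}

The box in Lemma \ref{lem:local} is enlarged only by a power of $R/\Lambda$. An enlargement by a power of $R$ would lose the endpoint. Both lemmas are proved at the end of this section, after we have deduced Theorem \ref{thm:mult} from them.

\subsection{Estimates on one spectral scale}
We first combine the two lemmas by the argument of Fefferman and Stein \cite{Fef}. The smaller support for $\Lambda<R$ is exploited in a similar way in \cite{N1,N2}.

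\begin{proposition}\label{prop:piece}
Assume \eqref{eq:exponents}. There is $\eps>0$ such that for $T$ as in \eqref{eq:T} and $1\leq r\leq\Lambda$,
\[
\|Tf\|_p\lesssim(rR/\Lambda)^{-\eps}\,R^{d_1\gamma}\,\|m\|_q\,\|A_{E(r,\Lambda R)}f\|_p .
\]
\end{proposition}

\begin{proof}
Put $\kappa=R/\Lambda$ and $E=E(r,\Lambda R)$.

\medskip\noindent\textbf{Case 1: $q=2$.} Here $\gamma>1/(d_1+1)$, and we also allow $p=1$. Let $\|m\|_2=1$. Choose $p_0>p$ with $\gamma_0=1/p_0-1/2>1/(d_1+1)$, and let
\[
\|g\|_X=\Big(\int\|g(z,\cdot)\|_{L^2(\R^{d_2})}^{p_0}\,dz\Big)^{1/p_0}.
\]
By Plancherel's theorem in $u$, Lemma \ref{lem:restriction} and Minkowski's inequality,
\begin{equation}\label{eq:TX}
\|Tg\|_2\lesssim\kappa^{1/2}\Big(\int\|g^\mu\|_{p_0}^2\,d\mu\Big)^{1/2}\lesssim\kappa^{1/2}\|g\|_X .
\end{equation}
Since $p\leq p_0\leq2$, the quantity $\|g\|_X^p$ is a norm of $|g|^p$. Also $|g|^p=|E|^{-1}\int|g\one_{yE}|^p\,dy$. So Minkowski's inequality and H\"older's inequality in $z$ give
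\begin{equation}\label{eq:XA}
\|g\|_X^p\leq\frac1{|E|}\int_G\|g\one_{yE}\|_X^p\,dy\lesssim r^{d_1\gamma_0p}\,|E|^{-\gamma p}\,\|A_Eg\|_p^p .
\end{equation}

Let $B\supset E$ be the box of Lemma \ref{lem:local}, and put $f_x=f\one_{x(c_0B)}$. On $xB$ we have $|Tf|\leq|Tf_x|+|f|*|K\one_{G\setminus B}|$. Therefore
\[
\|Tf\|_p^p=\frac1{|B|}\int_G\|Tf\|_{L^p(xB)}^p\,dx\lesssim|B|^{\gamma p-1}\int_G\|Tf_x\|_2^p\,dx+R^{-Np}\|f\|_p^p .
\]
Moreover $A_Ef_x\leq\one_{x(c_0^2B)}A_Ef$, so that $\int\|A_Ef_x\|_p^p\,dx\lesssim|B|\,\|A_Ef\|_p^p$. With \eqref{eq:TX} and \eqref{eq:XA} we obtain
\[
\|Tf\|_p\lesssim\Big(\kappa^{1/2}r^{d_1\gamma_0}\big(|B|/|E|\big)^\gamma+R^{-N}\Big)\|A_Ef\|_p .
\]
Since $|B|/|E|\simeq\kappa^{\sigma Q}(\Lambda/r)^{d_1}$, the first term in the bracket is comparable to
\[
R^{d_1\gamma}\,\kappa^{\frac12-d_1\gamma+\sigma Q\gamma}\,r^{-d_1(\gamma-\gamma_0)} .
\]
Now $d_1\gamma>d_1/(d_1+1)>1/2$. Hence the exponents of $\kappa$ and $r$ are both negative when $\sigma$ is small. The term $R^{-N}$ is acceptable because $\kappa r\leq R$.

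\medskip\noindent\textbf{Case 2: $q>2$.} Put $\theta=2/q$ and $\gamma_1=\gamma/\theta=1/p_1-1/2$. By \eqref{eq:exponents} we have $1/(d_1+1)<\gamma_1\leq1/2$. Replacing $\widehat m$ by $\eta_0(\cdot/2R)\widehat m$, we extend the bilinear map $(m,f)\mapsto Tf$ to arbitrary $m$.

Let $\ell^t(L^2)$ refer to the partition in Lemma \ref{lem:boxes}(ii). By Case 1, the map is bounded from $L^2(\R)\times\ell^{p_1}(L^2)$ to $L^{p_1}$, with norm $O((\kappa r)^{-\eps}R^{d_1\gamma_1}|E|^{\gamma_1})$. By the spectral theorem, it is bounded from $L^\infty(\R)\times\ell^2(L^2)$ to $L^2$, with norm $O(1)$. Bilinear complex interpolation and Lemma \ref{lem:boxes}(ii) give the claim, with $\theta\eps$ in place of $\eps$.
\end{proof}

We can now sum over $R$.

\begin{proposition}\label{prop:scale}
Assume \eqref{eq:exponents} and let $\|F\|_{B^{\alpha(p)}_{q,\infty}}\leq1$. There is $\eps>0$ such that for all dyadic $\rho$ and all $f\in L^2(G)$,
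\[
\Big\|\sum_{R\geq\rho}(F_R\chi)(\CL)f\Big\|_p\lesssim\rho^{-\eps}\|A_\rho f\|_p .
\]
\end{proposition}

\begin{proof}
We have $\alpha(p)=d\gamma>1/q$, so Bernstein's inequality gives
\begin{equation}\label{eq:bernstein}
\sum_R\|F_R\|_\infty\lesssim\sum_RR^{1/q-\alpha(p)}\lesssim1 .
\end{equation}
The series thus converges in $L^2$, and it is enough to bound its partial sums. Note that $R^{d_1\gamma}\|F_R\|_q\leq R^{-d_2\gamma}$. By \eqref{eq:partition},
\[
(F_R\chi)(\CL)f=\sum_{1\leq D<R^2}g_{R,D}+g_R,
\]
where
\[
g_{R,D}=(F_R\chi)(\CL)\beta(DU)f,\qquad g_R=(F_R\chi)(\CL)\beta_0(R^2U)f .
\]

For $g_R$ we apply Proposition \ref{prop:piece} to the function $\beta_0(R^2U)f$, with $\Lambda=R$, $r=\rho$ and $\omega=\beta_0(\cdot/2)$. We then use Lemma \ref{lem:central} with the single term $D=H_D=R^2$. This gives $\|g_R\|_p\lesssim\rho^{-\eps}R^{-d_2\gamma}\|A_\rho f\|_p$, which is summable in $R$.

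We group the other terms according to the ratio $\kappa=R/D\in2^{\Z}$. Let $\Sigma_\kappa$ be the sum of the $g_{R,D}$ with this ratio and with $R\geq\rho$. Each $D$ occurs at most once in $\Sigma_\kappa$, and $g_{R,D}=\widetilde\beta(DU)g_{R,D}$. So by \eqref{eq:orth},
\begin{equation}\label{eq:Sigma}
\|\Sigma_\kappa\|_p^p\lesssim\sum_D\|g_{\kappa D,D}\|_p^p .
\end{equation}

\medskip\noindent\textbf{Case 1: $\kappa>1$.} Take $\Lambda=D$, $\omega=\widetilde\beta$ and $r=\max(1,\rho/\kappa)\leq D$. Put $H_D=DR$. Proposition \ref{prop:piece} gives
\[
\|g_{R,D}\|_p\lesssim(\kappa r)^{-\eps}(D/H_D)^{d_2\gamma}\|A_{E(r,H_D)}\beta(DU)f\|_p .
\]
The ratios $H_D/D=\kappa D$ are distinct. Also $\kappa r\geq(\kappa\rho)^{1/2}$ and $r\leq\rho$. From \eqref{eq:Sigma}, Lemma \ref{lem:central} and Lemma \ref{lem:boxes}(iii) we get
\[
\|\Sigma_\kappa\|_p\lesssim(\kappa\rho)^{-\eps/2}\|A_\rho f\|_p .
\]

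\medskip\noindent\textbf{Case 2: $\kappa\leq1$.} Take $\Lambda=R$, $\omega=\beta_0(\cdot/2)$ and $r=\rho$. Put $H_D=R^2>D$. Since $R^{-1}=\kappa D/H_D$, Proposition \ref{prop:piece} gives
\[
\|g_{R,D}\|_p\lesssim\rho^{-\eps}\kappa^{d_2\gamma}(D/H_D)^{d_2\gamma}\|A_{E(\rho,H_D)}\beta(DU)f\|_p .
\]
The ratios $H_D/D=\kappa^2D$ are again distinct. Hence, by \eqref{eq:Sigma} and Lemma \ref{lem:central},
\[
\|\Sigma_\kappa\|_p\lesssim\rho^{-\eps}\kappa^{d_2\gamma}\|A_\rho f\|_p .
\]
Both bounds are summable in $\kappa$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mult}}
Let $F^j=\varphi F(4^j\cdot)$, and assume $\|F^j\|_{B^{\alpha(p)}_{q,\infty}}\leq1$ for all $j$. The operator $\CL$ is injective on $L^2$, so $F(\CL)=\sum_jF^j(4^{-j}\CL)$ strongly. By Fatou's lemma we may suppose that only finitely many $F^j$ are nonzero. Put
\[
T_{j,R}=(F^j_R\chi)(4^{-j}\CL).
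\]
Let $f\in L^p\cap L^2$. Since $F^j=\chi^3F^j$, Lemma \ref{lem:atoms} gives
\[
F(\CL)f=\sum_l\sum_{W\in\CW_l}\sum_{j\geq j(W)}\sum_R\chi_jT_{j,R}\,a^l_{j,W}=I_1+I_2 .
\]
Here $I_1$ contains the terms with $R\geq2^{j-j(W)}$ and $I_2$ contains the others. The series converge in $L^2$, by \eqref{eq:bernstein} and Lemma \ref{lem:atoms}(i).

\medskip\noindent\textbf{Estimate for $I_1$.} For $k\geq0$ let $b_{j,k}$ be the sum of the $a^l_{j,W}$ over all $l$ and all $W\in\CW_l$ with $j(W)=j-k$. These functions live on disjoint sets and $p\leq2$. Therefore
\[
\|A_{2^{k-j}}b_{j,k}\|_p^p\leq\sum_{l,W}\|A_{2^{k-j}}a^l_{j,W}\|_p^p\lesssim\sum_{l,W}|W|^{1-p/2}(c^l_W)^p,
\]
with the same range of summation. For fixed $k$, each pair $(l,W)$ occurs for only one $j$. We use \eqref{eq:orth}, a rescaling of Proposition \ref{prop:scale}, and Lemma \ref{lem:atoms}(ii),(iii) to get
\[
\Big\|\sum_j\chi_j\sum_{R\geq2^k}T_{j,R}b_{j,k}\Big\|_p^p\lesssim2^{-\eps kp}\sum_j\|A_{2^{k-j}}b_{j,k}\|_p^p\lesssim2^{-\eps kp}\|f\|_p^p .
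\]
Taking $p$-th roots and summing in $k$ gives $\|I_1\|_p\lesssim\|f\|_p$.

\medskip\noindent\textbf{Estimate for $I_2$.} Write $I_2=\sum_lg_l$ and $g_l=\sum_{W\in\CW_l}g_{l,W}$, where
\[
g_{l,W}=\sum_{j\geq j(W)}\ \sum_{R<2^{j-j(W)}}\chi_jT_{j,R}\,a^l_{j,W}.
\]
For each $R$ we use orthogonality in $j$ and the disjointness of the cubes in $\CW_l$. Summing in $R$ as in \eqref{eq:bernstein}, we obtain
\begin{equation}\label{eq:L2}
\|g_{l,W}\|_2\lesssim c^l_W,\qquad\|g_l\|_2^2\lesssim\sum_{W\in\CW_l}(c^l_W)^2\lesssim4^lV_l .
\end{equation}

The Fourier transform of $F^j_R$ is uniformly bounded and supported in $[-R,R]$. Fourier inversion and Lemma \ref{lem:speed} then show that the kernel of $\sum_{R<\rho}(F^j_R\chi^2)(\CL)$ has $L^1$ norm $O(\rho^{-1})$ on $\{|x|\geq C\rho\}$. Let $W^*$ be the $C2^{-j(W)}$-neighbourhood of $W$. We apply \eqref{eq:L2} on $W^*$, and the kernel bound with $\rho=2^{j-j(W)}$ outside $W^*$. This gives
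\[
\|g_{l,W}\|_1\lesssim|W|^{1/2}c^l_W+\sum_{j\geq j(W)}2^{j(W)-j}\|a^l_{j,W}\|_1\lesssim|W|^{1/2}c^l_W .
\]
So $\|g_l\|_1\lesssim2^lV_l$ by Lemma \ref{lem:atoms}(iii).

For $k\in\Z$ we apply Chebyshev's inequality in $L^1$ to $\sum_{l>k}g_l$ and in $L^2$ to $\sum_{l\leq k}g_l$. With $v_l=2^{lp}V_l$, the result is
\[
2^{kp}\big|\{|I_2|>2^k\}\big|\lesssim\sum_{l>k}2^{(k-l)(p-1)}v_l+\Big(\sum_{l\leq k}2^{(l-k)(1-p/2)}v_l^{1/2}\Big)^2 .
\]
Since $1<p<2$, summation in $k$ and Young's inequality give $\|I_2\|_p^p\lesssim\sum_lv_l\lesssim\|f\|_p^p$. This proves Theorem \ref{thm:mult}, given the two lemmas. \qed

\subsection{Proof of Lemma \ref{lem:restriction}}
We first prove the spectral cluster bound
\begin{equation}\label{eq:cluster}
\big\|\one_{[\lambda,\lambda+1/\Lambda]}(\CL^\mu)g\big\|_2^2\lesssim\Lambda^{-1}\|g\|_{p_0}^2,\qquad\tfrac18\leq\lambda\leq8 .
\end{equation}
For the isotropic twisted Laplacian this is contained in the work of Koch and Ricci \cite{KR}, and anisotropic versions are used in \cite{N2}. We include a short proof by the method of Tomas \cite{Tom}.

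Choose $c>0$ so that $|s|b_j\leq1$ for $|s|\leq c\Lambda$. Let $\eta\geq0$ be a Schwartz function with $\eta\geq1$ on $[0,1]$ and $\supp\widehat\eta\subset[-c,c]$. It suffices to show that the positive operator
\[
P=\Lambda\,\eta\big(\Lambda(\CL^\mu-\lambda)\big)e^{-\CL^\mu}=\frac1{2\pi}\int\widehat\eta(s/\Lambda)\,e^{-is\lambda}e^{is\CL^\mu}e^{-\CL^\mu}\,ds
\]
has norm $O(1)$ from $L^{p_0}$ to $L^{p_0'}$. A smooth partition of unity in $s$ gives $P=\sum_SP_S$, with $S\lesssim\Lambda$ dyadic. Here $|s|\lesssim1$ in $P_1$ and $|s|\simeq S$ in the other terms. Clearly $\|P_S\|_{2\to2}\lesssim S$. We claim that
\begin{equation}\label{eq:disp}
\|P_S\|_{1\to\infty}\lesssim S^{1/2-n}.
\end{equation}

By \eqref{eq:mehler}, the kernel of $e^{-t\CL^\mu}$ is dominated by the Euclidean heat kernel. Writing the integrand with a factor $e^{-\CL^\mu/2}$ on each side gives \eqref{eq:disp} for $S=1$. For $S>1$ we may drop the factor $e^{-\CL^\mu}$, which is a contraction on $L^1$. By \eqref{eq:mehler}, the remaining kernel is $\int a(s)e^{i\phi(s)}\,ds$. The amplitude $a$ has supremum and total variation $O(S^{-n})$, and
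\[
\phi(s)=-s\lambda-\frac14\sum_jb_j\cot(sb_j)|z^{(j)}|^2 .
\]
For $|s|\simeq S$ and $|s|\leq c\Lambda$ we have
\[
\phi'(s)=-\lambda+\frac14\sum_j\frac{b_j^2|z^{(j)}|^2}{\sin^2(sb_j)},\qquad|\phi''(s)|\simeq\frac{|z|^2}{S^3}.
\]
If $|z|/S$ is smaller than a suitable constant, then $|\phi'|\gtrsim1$ and $\phi'$ is monotone on each side of the origin. The integral is then $O(S^{-n})$. Otherwise $|\phi''|\gtrsim S^{-1}$, and van der Corput's lemma gives $O(S^{1/2-n})$. This proves \eqref{eq:disp}.

Interpolation yields $\|P_S\|_{p_0\to p_0'}\lesssim S^{1-(d_1+1)(1/p_0-1/2)}$. The exponent is negative, so \eqref{eq:cluster} follows.

Now cover $[\frac18,8]$ by consecutive intervals $I$ of length $1/\Lambda$. By Bernstein's inequality,
\[
\sum_I\sup_I|m|^2\lesssim\Lambda\|m\|_2^2+\|m\|_2\|m'\|_2\lesssim R\|m\|_2^2 .
\]
The lemma follows from this, \eqref{eq:cluster} and orthogonality. \qed

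\subsection{Proof of Lemma \ref{lem:local}}
Let $v_s$ be the kernel of $e^{is\CL}\chi(\CL)\omega(\Lambda U)$. Then $K=(2\pi)^{-1}\int\widehat m(s)v_s\,ds$ and $\|\widehat m\|_1\lesssim R^{1/2}\|m\|_2$. So it suffices to prove $\|v_s\|_{L^1(G\setminus B)}\lesssim R^{-N}$ for $|s|\leq2R$.

The function $v_s$ arises from the kernel of $e^{is\CL}\chi(\CL)$ by convolution in $u$ with a Schwartz function at scale $\Lambda$. That function has mass $O((\Lambda/r^2)^N)$ on $\{|u|\gtrsim r^2\}$. Hence \eqref{eq:planch} and Lemma \ref{lem:speed} give $\|v_s\|_2\lesssim1$ and
\begin{equation}\label{eq:vs}
\|v_s\|_{L^1(|x|\geq r)}+\|v_s\|_{L^2(|x|\geq r)}\lesssim r^{-N}\qquad\text{for }r\geq C(\Lambda+|s|).
\end{equation}
This settles the case $\Lambda=R$.

Let $\kappa=R/\Lambda>1$. By \eqref{eq:vs} with $r\simeq R$ and the Cauchy--Schwarz inequality, it is enough to show $\|v_s\|_{L^2(G\setminus B)}\lesssim R^{-N}$. From now on let $r=C_1\kappa^\sigma\Lambda$ with $C_1$ large. Note that $r\geq R^\sigma$.

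We first localise in $z$. We have
\[
|L_\nu(t)|\leq\sum_{l=0}^\nu\binom\nu l\frac{t^l}{l!}\leq5^\nu e^{t/4},\qquad t\geq0 .
\]
On the support of $\omega(\Lambda\,\cdot)$ all the $b_j$ are comparable to $\Lambda^{-1}$. So only indices $\nu_j\lesssim\Lambda$ contribute to \eqref{eq:laguerre}, and $|v_s^\mu(z)|\lesssim\exp(C\Lambda-c|z|^2/\Lambda)$. If $C_1$ is large, Plancherel's theorem gives
\begin{equation}\label{eq:zloc}
\|v_s\|_{L^2(|z|>r)}\lesssim e^{-c'r}\lesssim R^{-N}\qquad\text{for all }s\in\R .
\end{equation}

To localise in $u$ we divide the time into $\kappa$ steps. Let
\[
Y_l=\{(z,u):|z|\leq r,\ |u|\leq C_2(l+1)r^2\}.
\]
By the group law we can choose $C_2$ so that $\{|x|\leq r\}\subset Y_0$ and
\begin{equation}\label{eq:step}
Y_l\cdot\{|x|\leq r\}\subset\{|u|\leq C_2(l+2)r^2\}\qquad\text{for all }l\geq0 .
\end{equation}
Put $\tau=s/\kappa$, so that $|\tau|\leq2\Lambda$, and let $e_l=\|v_{l\tau}\|_{L^2(G\setminus Y_l)}$. Then $e_0\lesssim R^{-N}$ by \eqref{eq:vs}.

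The operator $Z=e^{i\tau\CL}\widetilde\chi(\CL)$ is a contraction on $L^2$. By Lemma \ref{lem:speed}, its kernel has $L^1$ norm $O(R^{-N})$ on $\{|x|\geq r\}$. Write
\[
v_{(l+1)\tau}=Z(v_{l\tau}\one_{Y_l})+Z(v_{l\tau}\one_{G\setminus Y_l}).
\]
By \eqref{eq:step}, the first term has $L^2$ norm $O(R^{-N})$ on $\{|u|>C_2(l+2)r^2\}$. The second has $L^2$ norm at most $e_l$. Together with \eqref{eq:zloc} this gives $e_{l+1}\leq e_l+O(R^{-N})$, and so $e_\kappa\lesssim R^{1-N}$. Finally $\kappa r^2\simeq\kappa^{2\sigma}\Lambda R$, so $Y_\kappa\subset B$ when $C$ is large. \qed

\section{Bochner--Riesz means and sharpness}\label{sec:sharp}

The lower bounds come from the following lemma. It adapts the stationary phase argument of \cite{MM2} to multipliers concentrated near one point of the spectrum.

\begin{lemma}\label{lem:lower}
There is $a\in C_c^\infty(\frac12,2)$ such that the functions
\[
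\Phi_R(\lambda)=\int a(s)e^{iRs(\lambda-1)}\,ds
\]
satisfy $\|\Phi_R(\CL)\|_{L^p\to L^p}\gtrsim R^{\delta(p)}$ for $1\leq p\leq2$ and all large $R$.
\end{lemma}

\begin{proof}
Let $\omega\in C_c^\infty(\R^{d_2})$ and let $f_R$ be the kernel of $e^{-\CL}\omega(RU)$. Then $\|f_R\|_1\lesssim1$ and $\|f_R\|_\infty\lesssim R^{-d_2}$, so $\|f_R\|_p\lesssim R^{-d_2/p'}$.

The prefactor in \eqref{eq:mehler} and the function
\[
\Theta(\zeta)=\sum_jb_j\coth(\zeta b_j)|z^{(j)}|^2=\frac{|z|^2}\zeta+\frac\zeta3|J_\mu z|^2+O(|\mu|^4)
\]
are given by convergent power series in $J_\mu^2$ for $\mu$ near $0$ and $\zeta$ near $-i$. They are therefore smooth there in all variables. Moreover $R\big(\Theta(R^{-1}-is)-\Theta(-is)\big)$ is locally bounded with all its derivatives, uniformly for large $R$.

Let $a$ be supported near $1$ and $\omega$ near $0$. We insert \eqref{eq:mehler} with $\zeta=1-iRs$ and replace $\mu$ by $\mu/R$. For bounded $(z,u)$ this gives
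\[
\Phi_R(\CL)f_R(Rz,R^2u)=R^{-n-d_2}\iint e^{iR\Psi}\,a(s)\,\omega(\mu)\,w_R(s,\mu,z)\,ds\,d\mu .
\]
Here $|w_R|\simeq1$, the derivatives of $w_R$ are bounded uniformly in $R$, and $\Psi$ is the real phase
\[
\Psi=-s-\frac{|z|^2}{4s}+\frac s{12}|J_\mu z|^2+\mu\cdot u+O(|\mu|^4).
\]

Fix $z_0$ with $|z_0|=2$. For $(z,u)=(z_0,0)$ the phase has a critical point at $(s,\mu)=(1,0)$. The Hessian there is block diagonal, with $\partial_s^2\Psi=-2$. Its $\mu$-block is positive definite, because $J_\mu z_0\neq0$ for $\mu\neq0$. Take $a(1)=\omega(0)=1$ and let the supports be sufficiently small. Stationary phase with parameters \cite[Theorem 7.7.6]{Hor} gives
\[
|\Phi_R(\CL)f_R(Rz,R^2u)|\gtrsim R^{-n-d_2-(d_2+1)/2}
\]
for $(z,u)$ in a fixed neighbourhood of $(z_0,0)$. Hence
\[
\frac{\|\Phi_R(\CL)f_R\|_p}{\|f_R\|_p}\gtrsim R^{\frac Qp-n-d_2-\frac{d_2+1}2+\frac{d_2}{p'}}=R^{\delta(p)} .\qedhere
\]
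\end{proof}

\subsection{Proof of Theorem \ref{thm:BR}}
By duality we may take $p<2$. By homogeneity, the norm of $(1-\CL/t)_+^\delta$ does not depend on $t$.

Let $\delta\geq\delta(p)$, and note that $\delta(p)>0$. The Fourier transform of $\lambda\mapsto\varphi(\lambda)(1-t\lambda)_+^\delta$ is $O((1+|s|)^{-1-\delta})$, uniformly in $t$. These functions are therefore bounded in $B^{\delta+1/2}_{2,\infty}\subset B^{\alpha(p)}_{2,\infty}$, and Theorem \ref{thm:mult} applies with $q=2$.

Conversely, suppose that $(1-\CL)_+^\delta$ is bounded on $L^p$. With $a$ as in Lemma \ref{lem:lower}, define the Schwartz function $\psi(y)=\int(-is)^{\delta+1}a(s)e^{isy}\,ds$. The formula for the Fourier transform of $y_+^\delta$ gives
\[
\Phi_R(\lambda)=\frac{R^{\delta+1}}{\Gamma(\delta+1)}\int_0^\infty t^\delta(1-\lambda/t)_+^\delta\,\psi\big(R(t-1)\big)\,dt,\qquad\lambda\geq0 .
\]
Hence $\|\Phi_R(\CL)\|_{L^p\to L^p}\lesssim R^\delta$, and Lemma \ref{lem:lower} forces $\delta\geq\delta(p)$. \qed

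\subsection{Proof of Theorem \ref{thm:weak}}
For large dyadic $R$ let $m^R=R^{-(d-1)/2}\Phi_R$. Then
\[
\supp\widehat{m^R}\subset[-2R,2R],\qquad\|m^R\|_2\simeq R^{-d/2},\qquad\|m^R\chi\|_{H^{d/2}}\lesssim1 .
\]
Let $\mathcal K_R=R^QK_{m^R\chi}\circ\delta_R$, which is the kernel of $(m^R\chi)(R^{-2}\CL)$. All Schwartz seminorms of $(1-\chi)m^R$ are $O(R^{-N})$. So Lemma \ref{lem:lower} with $p=1$ gives $\|\mathcal K_R\|_1\gtrsim1$. By Lemma \ref{lem:speed}, there is then a fixed ball $B_0$ with
\begin{equation}\label{eq:mass}
\int_{B_0}|\mathcal K_R|\gtrsim1 .
\end{equation}

Split $\mathcal K_R=\sum_{\Lambda\leq R}\mathcal K_{R,\Lambda}$ by means of \eqref{eq:partition} with $D_0=R$, and write $\kappa=R/\Lambda$. Lemma \ref{lem:restriction} with $p_0=1$ and Plancherel's theorem give
\[
\|\mathcal K_{R,\Lambda}\|_2^2\lesssim R^Q\Lambda^{-d_2}\kappa R^{-d}=\kappa^{1+d_2}.
\]
After rescaling, the box of Lemma \ref{lem:local} has measure $\simeq\kappa^{\sigma Q-d}$. Taking $\sigma=1/(2Q)$ and using $d_1\geq2$, we get $\|\mathcal K_{R,\Lambda}\|_1\lesssim\kappa^{-1/4}$. By H\"older's inequality and summation in $\Lambda$, there is $t>1$ with $\sup_R\|\mathcal K_R\|_t<\infty$. Together with \eqref{eq:mass}, this shows that $|\mathcal K_R|\geq c$ on a subset of $B_0$ of measure at least $c$, where $c>0$ does not depend on $R$.

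Take any $k$ distinct large dyadic numbers $R$. All these subsets lie in $B_0$, so $\sum_R|\mathcal K_R|^2\gtrsim k$ on a set of measure $\gtrsim1$. By the Khintchine and Paley--Zygmund inequalities and Fubini's theorem, there is a choice of signs with
\[
\Big\|\sum_R\pm\mathcal K_R\Big\|_{L^{1,\infty}}\gtrsim\sqrt k .
\]
This sum is the kernel of $F(\CL)$, where $F(\lambda)=\sum_R\pm(m^R\chi)(R^{-2}\lambda)$. Testing on an approximate identity gives $\|F(\CL)\|_{L^1\to L^{1,\infty}}\gtrsim\sqrt k$. On the other hand, only boundedly many terms contribute to each $\varphi F(t\,\cdot)$, so $\sup_t\|\varphi F(t\,\cdot)\|_{H^{d/2}}\lesssim1$. Letting $k\to\infty$ proves the theorem. \qed

\section{Appendix}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:speed}]
Let $m(\tau)=e^{is\tau^2}\psi(\tau^2)$. If $C$ is large, integration by parts shows that $\widehat m(t)$ and its derivatives are $O(|t|^{-N})$ for $|t|\geq r/2$. Define the even function $m^r$ by $\widehat{m^r}=(1-\eta_0(\cdot/r))\widehat m$. Then $|m^r(\tau)|\lesssim r^{-N}(1+|\tau|)^{-N}$.

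By finite propagation speed, $k_s$ agrees with the kernel of $m^r(\sqrt\CL)$ on $\{|x|\geq r\}$. So \eqref{eq:planch} gives the $L^2$ bound. The $L^1$ bound follows by the Cauchy--Schwarz inequality on the annuli $2^lr\leq|x|\leq2^{l+1}r$, $l\geq0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:boxes}]
Part (i) follows from H\"older's inequality and the identity $\|f\|_p^p=|E|^{-1}\int\|f\|_{L^p(xE)}^p\,dx$.

For (ii), let $E^\circ=c_0^{-2}E$ and choose a maximal family of disjoint translates $x_iE^\circ$. The sets $x_i(c_0^{-1}E)$ cover $G$, so there is a partition with $E_i\subset x_i(c_0^{-1}E)$. If $x\in x_iE^\circ$, then $E_i\subset xE$. Integrating over the sets $x_iE^\circ$ gives the lower bound for $\|A_Ef\|_p^p$.

For the upper bound, fix $c\geq1$ and use $(A_{cE}f)^p\leq\sum_i\big(A_{cE}(f\one_{E_i})\big)^p$. The $i$-th term is at most $|E|^{-p/2}\|f\|_{L^2(E_i)}^p$ and is supported in a set of measure $O_c(|E|)$. This proves (ii), and it also shows that $\|A_{cE}f\|_p\lesssim_c\|A_Ef\|_p$.

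Finally, if $E\subset E'$, then $A_{E'}(A_Ef)\lesssim A_{c_0E'}f$ pointwise. By (i) and the last inequality,
\[
\|A_Ef\|_p\leq\|A_{E'}A_Ef\|_p\lesssim\|A_{E'}f\|_p .\qedhere
\]
\end{proof}

\begin{thebibliography}{MNSS26}

\bibitem[BJ25]{BJ} R.~Basak and K.~Jotsaroop, \emph{On Hardy spaces associated with the twisted Laplacian and sharp estimates for the corresponding wave operator}, arXiv preprint, September 2025.

\bibitem[BCGW22]{BCGW} R.~Bramati, P.~Ciatti, J.~Green and J.~Wright, \emph{Oscillating spectral multipliers on groups of Heisenberg type}, Rev. Mat. Iberoam. \textbf{38} (2022).

\bibitem[CF80]{CF} S.-Y.~A. Chang and R.~Fefferman, \emph{A continuous version of duality of $H^1$ with BMO on the bidisc}, Ann. of Math. \textbf{112} (1980).

\bibitem[Chr87]{C1} M.~Christ, \emph{Weak type endpoint bounds for Bochner--Riesz multipliers}, Rev. Mat. Iberoam. \textbf{3} (1987).

\bibitem[Chr90]{C2} M.~Christ, \emph{A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral}, Colloq. Math. \textbf{60/61} (1990).

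\bibitem[Chr91]{C3} M.~Christ, \emph{$L^p$ bounds for spectral multipliers on nilpotent groups}, Trans. Amer. Math. Soc. \textbf{328} (1991).

\bibitem[Fef73]{Fef} C.~Fefferman, \emph{A note on spherical summation multipliers}, Israel J. Math. \textbf{15} (1973).

\bibitem[FS82]{FS} G.~B. Folland and E.~M. Stein, \emph{Hardy spaces on homogeneous groups}, Princeton University Press, 1982.

\bibitem[GLY09]{GLY} L.~Grafakos, L.~Liu and D.~Yang, \emph{Vector-valued singular integrals and maximal functions on spaces of homogeneous type}, Math. Scand. \textbf{104} (2009).

\bibitem[Heb93]{Heb} W.~Hebisch, \emph{Multiplier theorem on generalized Heisenberg groups}, Colloq. Math. \textbf{65} (1993).

\bibitem[HNS11]{HNS} Y.~Heo, F.~Nazarov and A.~Seeger, \emph{Radial Fourier multipliers in high dimensions}, Acta Math. \textbf{206} (2011).

\bibitem[Her54]{Herz} C.~S. Herz, \emph{On the mean inversion of Fourier and Hankel transforms}, Proc. Nat. Acad. Sci. U.S.A. \textbf{40} (1954).

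\bibitem[H\"or90]{Hor} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, second edition, Springer, 1990.

\bibitem[Hul84]{Hul} A.~Hulanicki, \emph{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. \textbf{78} (1984).

\bibitem[Jaw77]{Jaw} B.~Jawerth, \emph{Some observations on Besov and Lizorkin--Triebel spaces}, Math. Scand. \textbf{40} (1977).

\bibitem[KST82]{KST} C.~E. Kenig, R.~J. Stanton and P.~A. Tomas, \emph{Divergence of eigenfunction expansions}, J. Funct. Anal. \textbf{46} (1982).

\bibitem[Kim18]{Kim} J.~Kim, \emph{Endpoint bounds for a class of spectral multipliers on compact manifolds}, Indiana Univ. Math. J. \textbf{67} (2018).

\bibitem[KR07]{KR} H.~Koch and F.~Ricci, \emph{Spectral projections for the twisted Laplacian}, Studia Math. \textbf{180} (2007).

\bibitem[MM14]{MM1} A.~Martini and D.~M\"uller, \emph{Spectral multiplier theorems of Euclidean type on new classes of two-step stratified groups}, Proc. Lond. Math. Soc. \textbf{109} (2014).

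\bibitem[MM16]{MM2} A.~Martini and D.~M\"uller, \emph{Spectral multipliers on $2$-step groups: topological versus homogeneous dimension}, Geom. Funct. Anal. \textbf{26} (2016).

\bibitem[MMe90]{MaMe} G.~Mauceri and S.~Meda, \emph{Vector-valued multipliers on stratified groups}, Rev. Mat. Iberoam. \textbf{6} (1990).

\bibitem[Mel86]{Mel} R.~Melrose, \emph{Propagation for the wave group of a positive subelliptic second-order differential operator}, in Hyperbolic equations and related topics, Academic Press, 1986.

\bibitem[MNSS26]{MNSS} D.~M\"uller, L.~Niedorf, A.~Seeger and B.~Stovall, \emph{Bochner--Riesz means on the Heisenberg group}, arXiv:2607.02189.

\bibitem[MSe15]{MSe} D.~M\"uller and A.~Seeger, \emph{Sharp $L^p$ bounds for the wave equation on groups of Heisenberg type}, Anal. PDE \textbf{8} (2015).

\bibitem[MSt94]{MSt} D.~M\"uller and E.~M. Stein, \emph{On spectral multipliers for Heisenberg and related groups}, J. Math. Pures Appl. \textbf{73} (1994).

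\bibitem[Nie22]{N1} L.~Niedorf, \emph{An $L^p$-spectral multiplier theorem with sharp $p$-specific regularity bound on Heisenberg type groups}, arXiv:2203.01307.

\bibitem[Nie24]{N2} L.~Niedorf, \emph{Spectral multipliers on M\'etivier groups}, arXiv:2412.07920.

\bibitem[LRS14]{LRS} S.~Lee, K.~M. Rogers and A.~Seeger, \emph{Square functions and maximal operators associated with radial Fourier multipliers}, in Advances in analysis: the legacy of Elias M. Stein, Princeton University Press, 2014.

\bibitem[See91]{See} A.~Seeger, \emph{Endpoint estimates for multiplier transformations on compact manifolds}, Indiana Univ. Math. J. \textbf{40} (1991).

\bibitem[Tao96]{Tao} T.~Tao, \emph{Weak-type endpoint bounds for Riesz means}, Proc. Amer. Math. Soc. \textbf{124} (1996).

\bibitem[Tom75]{Tom} P.~A. Tomas, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. \textbf{81} (1975).

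\end{thebibliography}

\end{document}
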